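\documentclass{amsart}

\usepackage{amssymb,amsmath,geometry}
\usepackage{hyperref}

\newcommand{\di}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\cm}{c_{\min}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\begin{document}

\title[Singularities for the variational wave equation]{Inevitable singularities of conservative solutions to the variational wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonconstant smooth solution of the variational wave equation of nematic liquid crystals, whose initial datum is constant outside a bounded interval, blows up in finite time, both forward and backward. No condition is imposed on the size, the sign or the shape of the datum. Moreover, the conservative continuation of the solution has singularities at arbitrarily large times. When the states at infinity are not critical points of the wave speed, we also locate these singularities. Outside the slowest light cone, the solution converges to a self-similar profile which depends only on the states at infinity and has infinitely many cusps, and the solution is singular near each of the corresponding rays. The proofs use the method of characteristics in a thin layer behind the leading edge of the wave.
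\end{abstract}

\keywords{formation of singularities, variational wave equation, conservative solution, self-similar asymptotics, method of characteristics}

\maketitle
\tableofcontents

\section{Introduction}

We study the singularities of (energy) conservative solutions to the variational wave equation: for $x,t\in\R$,
\begin{equation}\label{eq:VW}
u_{tt}-c(u)\big(c(u)u_x\big)_x=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1).
\end{equation}
This equation describes a planar director field in a nematic liquid crystal \cite{HS}, in which case
\begin{equation}\label{eq:LC}
c(u)^2=K_1\sin^2u+K_3\cos^2u,\qquad K_1,K_3>0,\quad K_1\ne K_3 .
\end{equation}
Its weakly nonlinear unidirectional waves obey the Hunter-Saxton equation. For that reduced model one knows exactly which solutions become singular, and where. The characteristics are explicit, and Gao, Liu and Wong \cite{GLW} used them to read off the singular part of the energy measure from the initial slope. Our aim is to answer the same question for \eqref{eq:VW}, where no explicit formula is available.

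For a smooth solution, the variables $R=u_t+c(u)u_x$ and $S=u_t-c(u)u_x$ satisfy
\begin{equation}\label{eq:RS}
R_t-cR_x=\frac{c'}{4c}(R^2-S^2),\qquad S_t+cS_x=\frac{c'}{4c}(S^2-R^2).
\end{equation}
Each equation is of Riccati type, but the quadratic term is opposed by the other family, and the coefficient may change sign. The following example shows that compact support alone does not force blow-up. Suppose that $c'\ge0$, that $u_0$ is constant, and that $u_1\le0$ is smooth with compact support. Then the square $-\|u_1\|_{L^\infty}\le R,S\le0$ is invariant for \eqref{eq:RS}, and the solution is smooth for all $t\ge0$; see Zhang and Zheng \cite{ZZ}. We will show that no such example exists for the physical wave speed \eqref{eq:LC}.

Throughout the paper we make the following assumption, which \eqref{eq:LC} satisfies.
\begin{enumerate}
\item[\textbf{(C)}] The function $c$ is smooth, positive and periodic. It has exactly two critical points in each period, and both are nondegenerate.
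\end{enumerate}
We write $\cm$ and $c_{\max}$ for the extreme values of $c$.

\begin{definition}
Let $\mathcal D$ be the set of pairs $(u_0,u_1)$ of $C^\infty$ functions such that $u_0'$ and $u_1$ have compact support. We write $u_\pm=u_0(\pm\infty)$. The datum is called trivial if $u_0'=u_1=0$.
\end{definition}

Each datum in $\mathcal D$ generates a global, H\"older continuous conservative solution $u$, constructed by Bressan and Zheng \cite{BZ}; see \cite{HR} for the semigroup and \cite{BCZ} for uniqueness. It coincides with the classical solution as long as the latter exists.

\begin{definition}
The singular set $\mathcal S$ consists of the points $(x,t)$ that have no neighborhood on which $u$ is Lipschitz continuous.
\end{definition}

Our main result is the following.

\begin{theorem}[Formation of singularities]\label{thm:main}
Assume \emph{(C)} and let $(u_0,u_1)\in\mathcal D$ be nontrivial. Then for every $T>0$ the set $\mathcal S$ contains points with $t>T$ and points with $t<-T$. In particular, the classical solution of \eqref{eq:VW} blows up in finite time, both forward and backward.
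\end{theorem}

Let us describe the mechanism. Suppose that a wave travels to the left into the state $u_-$. Label its characteristics by the energy $m$ between them and the leading edge. On the time scale $t\sim1/m$, a small energy $m$ can change $u$ by an amount of order one. A first approximation of this process is
\begin{equation}\label{eq:model}
u_{mt}=-k(u),\qquad u|_{m=0}=u_-,
\end{equation}
where $k$ has the sign of $c'$, and $u_m$ is proportional to $1/R$. Thus $u$ behaves like a pendulum in the potential $c$, and $R$ blows up whenever the pendulum turns. The true equation is more strongly coupled than \eqref{eq:model}, and we need three different arguments.
\begin{enumerate}
\item[(a)] If $c'(u_-)\ne0$, we show that the layer behind the edge converges to an oscillating self-similar solution of the full equation.
\item[(b)] If $u_-$ is a minimum point of $c$, the amplitude in the layer decays. We show that this is incompatible with the absence of singularities on an interval where $|R|$ increases.
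\item[(c)] If $u_-$ is a maximum point of $c$, the layer is unstable. We show that a solution without singularities develops a kink which connects $u_-$ to an adjacent maximum point and slowly widens. The widening contradicts the monotonicity of a combination of energy and momentum.
\end{enumerate}

In case (a) we can say where the singularities are.

\begin{theorem}[Temporal and spatial locations]\label{thm:profile}
Assume \emph{(C)}, let $(u_0,u_1)\in\mathcal D$ be nontrivial, and suppose that $c'(u_-)\neq0$ and $c'(u_+)\ne0$. Then there are continuous functions $U_\pm$ on $\{\xi:\pm\xi>\cm\}$ and speeds
\[
c(u_\pm)>\sigma_1^\pm>\sigma_2^\pm>\cdots,\qquad \lim_{n\to\infty}\sigma_n^\pm=\cm,
\]
which depend only on $c$ and $u_\pm$, such that the following statements hold.
\begin{enumerate}
\item[(i)] (Profile) We have $U_\pm(\xi)=u_\pm$ for $|\xi|\ge c(u_\pm)$, and $U_\pm(\xi)$ tends to a minimum point of $c$ as $|\xi|\to\cm$. For $\cm<|\xi|<c(u_\pm)$, the function $U_\pm$ is smooth except at $|\xi|=\sigma_n^\pm$, where it has cusps with exponent $2/3$.
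\item[(ii)] (Asymptotic behavior) For every $\sigma'>\cm$,
\[
\lim_{t\to+\infty}\ \sup_{\pm x\ge\sigma't}\big|u(x,t)-U_\pm(x/t)\big|=0 .
\]
\item[(iii)] (Singular rays) For every $n$, the distance from the point $(\pm\sigma_n^\pm t,t)$ to $\mathcal S$ is $O(t^{3/4})$ as $t\to+\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The profiles and the speeds do not depend on the shape of the datum, nor even on its energy. We make no claim about the interior of the cone $|x|\le\cm t$, or about data with noncompact tails.
\end{remark}

Blow-up for \eqref{eq:VW} was discovered by Glassey, Hunter and Zheng \cite{GHZ}, for a family of concentrated unidirectional data near a state with $c'\ne0$. Sugiyama \cite{Su1,Su2} constructed blow-up solutions of related non-variational equations, and Galtung and Grunert \cite{GG} gave criteria along characteristics which guarantee that a wave breaks in the near future. These results rest on the Riccati term in \eqref{eq:RS} and require suitably prepared data. To our knowledge, it was not known whether \eqref{eq:VW}--\eqref{eq:LC} has any nontrivial global smooth solution with localized data. Theorem \ref{thm:main} is a counterpart of the theorems of Lax \cite{Lax} and John \cite{John} on genuinely nonlinear systems, which do not apply to \eqref{eq:VW}.

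The structure of $\mathcal S$ on bounded time intervals was described for generic data by Bressan and Chen \cite{BC} and by Bressan, Huang and Yu \cite{BHY}. For the Hunter-Saxton equation, the large-time limit is a kink-wave determined by the energy; see \cite{GLW2}. The model \eqref{eq:model} is the form in which Bressan, Zhang and Zheng \cite{BZZ} solved the asymptotic variational wave equations. For $k=\sin$ it is the characteristic sine-Gordon equation. A self-similar layer at the edge of the light cone is known in that integrable setting, both for stable and for unstable media; see Li and Miller \cite{LM} and the references therein. We use no integrability. The kink in case (c) is one of the traveling waves of \cite{GHZ2}, and our characteristic variables are square roots of those of \cite{BZ}.

The paper is arranged as follows. Section \ref{sec:char} introduces the characteristic variables and reduces Theorem \ref{thm:main} to a statement about a Goursat problem. Section \ref{sec:noncrit} treats case (a) and proves Theorem \ref{thm:profile}. Section \ref{sec:crit} treats cases (b) and (c). Two elementary facts are collected in Appendix \ref{app}. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$.

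\section{Conservative solutions via characteristics}\label{sec:char}

\subsection{Global characteristics}
Fix a datum in $\mathcal D$, and choose $r$ such that $u_0'$ and $u_1$ are supported in $(-r,r)$. Label the backward characteristics by $X$ and the forward characteristics by $Y$, with $X=-Y=x$ at $t=0$. The system of Bressan and Zheng reads
\begin{gather*}
u_X=\frac{\sin w}{4c}\mathsf p,\quad w_Y=\frac{c'}{8c^2}(\cos z-\cos w)\mathsf q,\quad \mathsf p_Y=\frac{c'}{8c^2}(\sin z-\sin w)\mathsf{pq},\quad x_X=ct_X=\frac{1+\cos w}4\mathsf p,\\
u_Y=\frac{\sin z}{4c}\mathsf q,\quad z_X=\frac{c'}{8c^2}(\cos w-\cos z)\mathsf p,\quad \mathsf q_X=\frac{c'}{8c^2}(\sin w-\sin z)\mathsf{pq},\quad -x_Y=ct_Y=\frac{1+\cos z}4\mathsf q .
\end{gather*}
On the line $X+Y=0$ one prescribes $u=u_0$, $w=2\arctan R$, $z=2\arctan S$, $\mathsf p=1+R^2$ and $\mathsf q=1+S^2$. We use the following known result (\cite{BZ}; see also \cite[Remark 1 and Lemma 1]{BC}). \emph{This problem has a smooth solution on $\R^2$ with $\mathsf p,\mathsf q>0$, and the image of $(X,Y)\mapsto(x,t,u)$ is the graph of the conservative solution.}

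We introduce
\[
(a,b)=c^{-1/4}\sqrt{\mathsf p}\,\Big(\cos\frac w2,\sin\frac w2\Big),\qquad
(\alpha,\beta)=c^{-1/4}\sqrt{\mathsf q}\,\Big(\cos\frac z2,\sin\frac z2\Big),\qquad
v=\int_{u_-}^u2\sqrt{c(u')}\di u',
\]
and we put $\gamma(v)=\ln c(u)$ and $\kappa(v)=\frac14\gamma'(v)=c'/(8c^{3/2})$. The function $\gamma$ is periodic, with two nondegenerate critical points in each period. The system becomes
\begin{equation}\label{eq:sys}
\begin{aligned}
a_Y&=-\kappa\alpha^2b,&\qquad b_Y&=-\kappa\beta^2a,&\qquad v_Y&=\alpha\beta,\\
\alpha_X&=-\kappa a^2\beta,&\qquad \beta_X&=-\kappa b^2\alpha,&\qquad v_X&=ab,
\end{aligned}
\end{equation}
together with
\begin{equation}\label{eq:xt}
t_X=\tfrac12e^{-\gamma/2}a^2,\qquad t_Y=\tfrac12e^{-\gamma/2}\alpha^2,\qquad x_X=\tfrac12e^{\gamma/2}a^2,\qquad x_Y=-\tfrac12e^{\gamma/2}\alpha^2 .
\end{equation}
Neither $(a,b)$ nor $(\alpha,\beta)$ ever vanishes. Where $a\alpha\ne0$ we have $R=b/a$ and $S=\beta/\alpha$. Since the characteristic speeds are bounded by $c_{\max}$,
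\begin{equation}\label{eq:time}
X+Y\le2c_{\max}\,t(X,Y)\qquad\text{for }X+Y\ge0 .
\end{equation}

\begin{lemma}\label{lem:sing}
Every boundary point of $\{a=0\}$ or of $\{\alpha=0\}$ is mapped into $\mathcal S$. If $T>0$ and $\mathcal S$ has no point with $t>T$, then $a\alpha\ne0$ wherever $t>T$.
\end{lemma}

\begin{proof}
Let $a(P)=0$, and suppose that $u$ is Lipschitz near the image of $P$. Then $|ab|=|v_X|\le Ca^2$ near $P$. As $b(P)\ne0$, this forces $a\equiv0$ near $P$, which proves the first statement for $a$. For the second one, fix $Y$. On the half-line $\{X:t(X,Y)>T\}$, the function $a$ vanishes either identically or nowhere. The first case is excluded by \eqref{eq:xt} and \eqref{eq:time}. The argument for $\alpha$ is the same.
\end{proof}

\subsection{Wave fronts}
The equations for $b$ and $\beta$ can be read as a linear homogeneous system with continuous coefficients. Hence we have the following uniqueness property.
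\begin{enumerate}
\item[\textbf{(U)}] If $b=0$ on a horizontal side of a rectangle and $\beta=0$ on a vertical side, then $b=\beta=0$ and $v$ is constant on the rectangle.
\end{enumerate}
For the same reason, $b=\beta=0$ and $u=u_-$ on $\{X\le-r,\ Y\ge r\}$, and $b=\beta=0$ and $u=u_+$ on $\{X\ge r,\ Y\le-r\}$. We say that the \emph{left front exists} if $b(\cdot,r)\not\equiv0$, and that the \emph{right front exists} if $\beta(r,\cdot)\not\equiv0$. By (U), at least one of them exists when the datum is nontrivial. The reflection $x\mapsto-x$ exchanges the two fronts.

Suppose that the left front exists, and rescale $x$ so that $c(u_-)=1$. Take any $r_1\ge r$. By (U) we have $b(\cdot,r_1)\not\equiv0$. Put $X_*=\inf\{X:b(X,r_1)\ne0\}\ge-r$. Then $v=b=\beta=0$ on $\{X\le X_*,\ Y\ge r\}$, and so $a\alpha\ne0$ there.

The equations \eqref{eq:sys}--\eqref{eq:xt} are invariant under a change of sign of $(a,b)$. They are also invariant under an increasing relabeling $X\mapsto\tilde X$, provided that $(a,b)$ is multiplied by $(\mathrm dX/\mathrm d\tilde X)^{1/2}$. The same holds for $Y$ and $(\alpha,\beta)$. We move $(X_*,r_1)$ to the origin and normalize $a$ and $\alpha$ on the axes. This produces an object of the following kind.

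\begin{definition}\label{def:front}
Let $\gamma(0)=0$ and $0<X_0\le1$. A front is a smooth solution of \eqref{eq:sys} on $[0,X_0]\times[0,\infty)$ with
\[
(v,\alpha,\beta)(0,Y)=(0,1,0),\qquad (a,b)(X,0)=(1,b_0(X)).
\]
Here $b_0$ is smooth on $(-\infty,X_0]$, vanishes for $X\le0$, and satisfies
\[
\rho(X):=\max_{[0,X]}|b_0|>0\qquad\text{for }X>0 .
\]
We write $m(X)=\int_0^Xb_0^2$ and $v_0(X)=v(X,0)=\int_0^Xb_0$. A front is called regular if $a>0$ and $\alpha>0$ everywhere.
\end{definition}

\begin{proposition}\label{prop:key}
No front is regular.
\end{proposition}

The proof occupies Sections \ref{sec:noncrit} and \ref{sec:crit}; see Propositions \ref{prop:noncrit}, \ref{prop:min} and \ref{prop:max}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By time reversal it suffices to consider positive times, and by reflection we may assume that the left front exists. Suppose that $\mathcal S$ has no point with $t>T$. Choose $r_1>r+2c_{\max}T$. By \eqref{eq:time} and Lemma \ref{lem:sing}, we have $a\alpha\ne0$ on $\{X\ge-r,\ Y\ge r_1\}$. The corresponding front is therefore regular, which contradicts Proposition \ref{prop:key}.
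\end{proof}

We end this section with some identities and symmetries. From \eqref{eq:sys} we get
\[
(e^{\pm\gamma/2}b^2)_Y=\mp(e^{\pm\gamma/2}\beta^2)_X,\qquad (e^{\pm\gamma/2}a^2)_Y=\mp(e^{\pm\gamma/2}\alpha^2)_X .
\]
The first pair expresses the conservation of energy and momentum. For a front, the upper signs give
\begin{equation}\label{eq:energy}
\begin{aligned}
\int_0^Xb^2(X',Y)\di X'+\int_0^Y\beta^2(X,Y')\di Y'&\le C\int_0^Xb^2(X',0)\di X',\\
\int_0^Y\alpha^2(X,Y')\di Y'&\le CY+C\int_0^Xa^2(X',0)\di X' .
\end{aligned}
\end{equation}
Combining the two signs, we find that
\begin{equation}\label{eq:QD}
\begin{aligned}
Q&:=-\int_0^X\sinh(\gamma/2)\,b^2\di X'&&\text{satisfies}& Q_Y&=\cosh(\gamma/2)\,\beta^2,\\
D&:=\int_0^X\cosh(\gamma/2)\,a^2\di X'&&\text{satisfies}& D_Y&=-\sinh(\gamma/2)\,\alpha^2 .
\end{aligned}
\end{equation}
For any constant $\mu\ne0$, the class of regular fronts is invariant under
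\begin{equation}\label{eq:sym}
(b,\beta,v)\mapsto\mu\,(b,\beta,v),\qquad\gamma(\cdot)\mapsto\gamma(\cdot/\mu).
\end{equation}
Finally, for $\e>0$ the \emph{rescaled front}
\begin{equation}\label{eq:scale}
(\e a,\ \e^{-1}b,\ \alpha,\ \e^{-2}\beta,\ v)(X,\e^{-2}Y)
\end{equation}
again solves \eqref{eq:sys} and satisfies \eqref{eq:energy}--\eqref{eq:QD}. The corresponding $x$ and $t$ are multiplied by $\e^2$. Its data on $Y=0$ are $a=\e$ and $b=\bb:=b_0/\e$. We write $\mm=m/\e^2$, so that $\mathrm d\mm=\bb^2\di X$. When we work with the rescaled front, we keep the letters $a,b,\alpha,\beta,v,Q$ for its components.

\section{Structure of singularities at a non-critical front}\label{sec:noncrit}

In this section $\kappa(0)\ne0$. The set $\{\gamma<0\}$ has a bounded component with endpoint $0$. Its closure contains exactly one critical point $v_*$ of $\gamma$, and $e^{\gamma(v_*)}=\cm$.

\subsection{The self-similar solution}
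Consider the ordinary differential equations
\begin{equation}\label{eq:ode}
V'=fg,\qquad f'=-\kappa(V)sg^3,\qquad(sg)'=-\kappa(V)f^3,\qquad V(0)=0,\quad f(0)=1,
\end{equation}
where $g$ is continuous at $s=0$. With $\gamma=\gamma(V)$, define
\[
\tau=\tfrac12e^{-\gamma/2}(f^2-sg^2),\qquad\chi=\tfrac12e^{\gamma/2}(f^2+sg^2),\qquad\sigma=\chi/\tau .
\]

\begin{lemma}\label{lem:ode}
Problem \eqref{eq:ode} has a unique solution on $[0,\infty)$, and $f\asymp1$, $\tau\asymp1$. The function $\sigma$ decreases strictly from $1$ to $\cm$, and $V(s)\to v_*$ as $s\to\infty$. The zeros of $g$ are simple and form a sequence $0<s_1<s_2<\cdots\to\infty$.
\end{lemma}

\begin{proof}
Writing $g(s)=-s^{-1}\int_0^s\kappa(V)f^3$, we obtain a unique local solution by contraction, and $g(0)=-\kappa(0)\ne0$. Since $(sg^2)'=-2\kappa f^3g-g^2$, a direct computation gives
\begin{equation}\label{eq:tauchi}
\tau'=\tfrac12e^{-\gamma/2}g^2,\qquad\chi'=-\tfrac12e^{\gamma/2}g^2,\qquad\sigma'=-\frac{f^2g^2}{2\tau^2},\qquad sg^2=\tau e^{-\gamma/2}(\sigma-e^\gamma).
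\end{equation}
Thus $\frac12\le\tau$ and $e^\gamma\tau\le\chi\le\frac12$. It follows that $\tau\asymp1$, $f\asymp1$ and $sg^2\le C$. Hence the solution is global, and $\int_0^\infty g^2<\infty$. Moreover $e^{\gamma(V)}\le\sigma<1$ for $s>0$, so $V$ stays in the component described above.

Put $\varrho=\sqrt s$ and $\psi=\varrho g$. Then $\psi$ is bounded, and
\begin{equation}\label{eq:pend}
\frac{\mathrm dV}{\mathrm d\varrho}=2f\psi,\qquad\frac{\mathrm d\psi}{\mathrm d\varrho}=-2\kappa(V)f^3-\frac\psi\varrho,\qquad\int_1^\infty\psi^2\,\frac{\mathrm d\varrho}\varrho<\infty .
\end{equation}
As $\psi$ is Lipschitz on $[1,\infty)$, there are $\varrho_n\to\infty$ such that $\psi\to0$ uniformly on $[\varrho_n,\varrho_n+1]$. By \eqref{eq:pend}, $\kappa(V)\to0$ on these intervals, so $V\to v_*$ there. The last identity in \eqref{eq:tauchi} then gives $\sigma\to\cm$ along this sequence. Since $\sigma$ is monotone and $e^{\gamma(V)}\le\sigma$, we get $\sigma\to\cm$ and $V\to v_*$ as $s\to\infty$.

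The vector $(V-v_*,\psi)$ never vanishes, for otherwise $V\equiv v_*$ by uniqueness. Hence the zeros of $g$ are simple, and $\sigma$ is strictly decreasing. Let $\vartheta$ be the polar angle of $(\psi,V-v_*)$. Then
\[
\frac{\mathrm d\vartheta}{\mathrm d\varrho}=2f\cos^2\vartheta+2f^3\frac{\kappa(V)}{V-v_*}\sin^2\vartheta+\frac{\sin\vartheta\cos\vartheta}\varrho .
\]
Since $\kappa'(v_*)>0$, this is bounded below by a positive constant for large $\varrho$. So $g$ has infinitely many zeros.
\end{proof}

\subsection{Convergence to the profile}

\begin{proposition}\label{prop:noncrit}
Fix $s_0>0$. For small $\e$, the rescaled front satisfies
\begin{equation}\label{eq:stab}
|v-V|+|\alpha-f|+|\beta-\mm g|\le C\e,\qquad|a-\bb Yg|+|b-\bb f|\le C\e(1+|\bb|)
\end{equation}
on $\{\mm\le s_0,\ Y\le2\}$. Here $V,f,g$ are evaluated at $s=\mm Y$, and $C$ may depend on $s_0$. Moreover, for each $n$ and all small $\e$, the function $a$ changes sign along a vertical segment on which $\mm=s_n+O(\e^{1/2})$ and $Y=1+O(\e^{1/2})$. In particular, the front is not regular.
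\end{proposition}

\begin{proof}
By \eqref{eq:ode}, the functions $(\hat a,\hat b,\hat\alpha,\hat\beta,\hat v)=(\bb Yg,\bb f,f,\mm g,V)$ solve \eqref{eq:sys}. They have the same data as the rescaled front on $X=0$, while $(\hat a,\hat b)=(0,\bb)$ on $Y=0$. Let
\[
E(X)=\max_{0\le Y\le2}\big(|v-\hat v|+|\alpha-\hat\alpha|+|\beta-\hat\beta|\big).
\]
As long as $E\le1$, Gronwall's inequality in $Y$ gives
\[
|a|+|b|\le C(\e+|\bb|),\qquad|a-\hat a|+|b-\hat b|\le C(\e+|\bb|E).
\]
The equations in $X$ then yield
\[
E(X)\le C\int_0^X\big[(\e+|\bb|)^2E+\e(\e+|\bb|)\big]\di X' .
\]
Since $X\le1$ and $\int_0^X\bb^2\le s_0$, we obtain $E\le C\e$, and \eqref{eq:stab} follows.

Now take $s_0>s_n$. The integral of $\bb^2$ over $\{|\mm-s_n|\le\e^{1/2}\}$ equals $2\e^{1/2}$. So this set contains a label $X$ with $|\bb(X)|\ge\e^{1/4}$. For this label, $a/\bb=Yg(\mm Y)+O(\e^{3/4})$. As $s_n$ is a simple zero of $g$, this expression has opposite signs at $Y=1\pm C\e^{1/2}$ if $C$ is large.
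\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
We may assume that the left front exists and that $c(u_-)=1$. We first prove the statements with the minus sign, using the front obtained with $r_1=r$.

(i) Put $U_-=u_-$ on $(-\infty,-1]$. Let $U_-(-\sigma(s))$ be the value of $u$ that corresponds to $v=V(s)$, and let $\sigma_n^-=\sigma(s_n)$. At $s_n$, the function $V-V(s_n)$ vanishes exactly to second order, and $\sigma-\sigma(s_n)$ exactly to third order. So (i) follows from Lemma \ref{lem:ode}.

(ii) On $X=0$ we have $x=x_0-Y/2$ and $t=t_0+Y/2$ for some constants $x_0,t_0$. Integrate \eqref{eq:xt} in $X$, and use \eqref{eq:stab} and \eqref{eq:tauchi}. In the rescaled variables this gives
\begin{equation}\label{eq:pos}
(x,t)=Y\big(-\chi(\mm Y),\tau(\mm Y)\big)+O(\e).
\end{equation}
We now return to the unscaled front and choose $\e=Y^{-1/2}$. Uniformly for $s:=m(X)Y\le s_0$, as $Y\to\infty$,
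\begin{equation}\label{eq:conv}
v=V(s)+O(Y^{-1/2}),\qquad x=-Y\chi(s)+O(Y^{1/2}),\qquad t=Y\tau(s)+O(Y^{1/2}).
\end{equation}

Choose $s_0$ with $\sigma(s_0)<\sigma'$. Consider a point with $x\le-\sigma't$ and $t$ large, and let $(X,Y)$ be a preimage. The points with $Y\le0$ and $t\ge0$ satisfy $x\ge-C$, so we must have $Y>0$. If $X\le0$, then $u=u_-$ and $x/t\le-1+O(1/t)$, so $u-U_-(x/t)=o(1)$.

If $X>0$, then $x\ge x_0-Y/2$ and $t\ge t_0+Y/2$, so $Y\asymp t$. By \eqref{eq:conv}, $x+\sigma't$ is positive at the labels with $m(X)Y=s_0$. It is also nondecreasing in $X$. Hence our point satisfies $s<s_0$. Now \eqref{eq:conv} gives $x/t=-\sigma(s)+o(1)$ and $v=V(s)+o(1)$. Statement (ii) follows from the uniform continuity of $U_-$ on $(-\infty,-\sigma(s_0)]$.

(iii) Given a large time $t$, take $\e^2=\tau(s_n)/t$. The segment in Proposition \ref{prop:noncrit} contains a boundary point of $\{a=0\}$. Its image lies in $\mathcal S$ by Lemma \ref{lem:sing}. By \eqref{eq:pos}, the image is $\e^{-2}\big[(-\chi(s_n),\tau(s_n))+O(\e^{1/2})\big]=(-\sigma_n^-t,t)+O(t^{3/4})$.

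It remains to show that the right front also exists. If it does not, then (U) gives $u=u_+$ on the set $x\ge r-c(u_+)t$. Since $c(u_+)>\cm$, statement (ii) implies that $U_-=u_+$ near $-\cm$. This contradicts (i), because $u_+$ is not a critical point of $c$. The statements with the plus sign now follow by reflection.
\end{proof}

\section{Formation of singularities at a critical front}\label{sec:crit}

\subsection{Fronts at a minimum of the wave speed}

\begin{proposition}\label{prop:min}
If $0$ is a minimum point of $\gamma$, the front is not regular.
\end{proposition}

\begin{proof}
Suppose that the front is regular. After decreasing $X_0$ and using \eqref{eq:sym} with $\mu=\pm1$, we may assume that $b_0(X_0)=\rho:=\rho(X_0)$, and that $\rho$ is as small as we wish. Constants depend only on $\gamma$.

\textbf{Step 1.} Since $\gamma\ge0$, the function $D$ in \eqref{eq:QD} is nonincreasing in $Y$. Together with \eqref{eq:energy}, this gives
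\[
\int_0^{X_0}a^2\di X\le C,\qquad\int_0^\infty\sinh(\gamma/2)\alpha^2\di Y\le C,\qquad\int_0^{X_0}b^2\di X\le C\rho^2 .
\]
Hence $|v|\le C\rho$. In this range, $\sinh(\gamma/2)\asymp v^2$, $|\kappa|\le C|v|$ and $\kappa'\asymp1$. For fixed $Y$, the equations in $X$ give $\max|\beta|\le C\rho^3\max|\alpha|$ and $\max|\alpha-1|\le C\rho\max|\beta|$. Therefore
\begin{equation}\label{eq:min1}
\alpha\asymp1,\qquad|\beta|\le C\rho^3,\qquad\int_0^\infty v^2(X,Y)\di Y\le C\quad\text{for every }X .
\end{equation}

\textbf{Step 2.} We show that $b$ stays close to $b_0$. Suppose that $|b|\le2\rho$ for $Y\le Y_1$. Then $\int_0^{Y_1}|Q|\di Y\le C\rho^2$ by \eqref{eq:min1}. Since $Q\le0$ and $Q_Y\ge\beta^2$, we obtain, for $Y\le Y_1$,
\begin{equation}\label{eq:min2}
\int_0^{Y_1}\beta^2\di Y\le|Q(X,0)|\le C\rho^4,\qquad\int_0^{Y_1}Y\beta^2\di Y\le\int_0^{Y_1}|Q|\di Y\le C\rho^2,\qquad Y|Q|\le C\rho^2 .
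\end{equation}
Also $a\le1+C\rho\sqrt Y$, by \eqref{eq:min1} and the Cauchy--Schwarz inequality. Thus
\[
|b-b_0|\le C\rho\int_0^{Y_1}\beta^2\big(1+\rho\sqrt Y\big)\di Y\le C\rho^5 .
\]
By continuity, all these bounds hold with $Y_1=\infty$. In addition,
\begin{equation}\label{eq:min3}
|\beta|\le C\int_0^X|v|b^2\di X'\le C\rho|Q|^{1/2}\le C\rho^2Y^{-1/2}.
\end{equation}

\textbf{Step 3.} Choose $X_1<X_2<X_0$ such that $b_0\ge\rho/3$ on $[X_1,X_0]$ and $b_0\le\rho/2$ on $[X_1,X_2]$. On $[X_1,X_0]$ we have $b\asymp\rho$, and $W:=a/b$ satisfies
\[
0<W\le C(\rho^{-1}+\sqrt Y),\qquad W_Y=-\kappa\alpha^2+\kappa\beta^2W^2 .
\]
By \eqref{eq:min2}, $\int_0^\infty|\kappa|\beta^2W^2\di Y\le C\rho^3$. Therefore
\begin{equation}\label{eq:min4}
W(X,Y)=\frac1{b_0(X)}-\int_0^Y\kappa\alpha^2\di Y'+O(\rho^3).
\end{equation}
By \eqref{eq:min1} and \eqref{eq:min3}, we have $|\beta|W\le C\rho^2$. Hence
\[
(\kappa\alpha^2)_X=ab\,\big(\kappa'\alpha^2-2\kappa^2\alpha\beta W\big)>0\qquad\text{on }[X_1,X_0].
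\]
We compare \eqref{eq:min4} at $X\in[X_1,X_2]$ and at $X_0$, and find
\[
W(X,Y)\ge W(X_0,Y)+\frac1\rho-C\rho^3\ge\frac1{2\rho}.
\]
Thus $v_X=Wb^2\ge\rho/C$ on $[X_1,X_2]$ for all $Y$. So $v(X_2,Y)-v(X_1,Y)$ is bounded below by a positive constant. This contradicts the last estimate in \eqref{eq:min1}.
\end{proof}

\subsection{Fronts at a maximum: the linear stage}
In the rest of this section, $0$ is a maximum point of $\gamma$, and we assume that the front is regular. We will reach a contradiction in Proposition \ref{prop:max}. Put $\omega=-\kappa$. By \eqref{eq:sym} we may assume that $\omega(v)=v+O(v^2)$. Since $\gamma\le0$, the function $Q$ is nonnegative and nondecreasing in both variables.

For the rescaled front, let $(A,B)$ and $(A^\sharp,B^\sharp)$ be the solutions of the linear system
\begin{equation}\label{eq:AB}
A_Y=\omega\alpha^2B,\qquad B_Y=\omega\beta^2A
\end{equation}
with the values $(0,1)$ and $(1,0)$ at $Y=0$, respectively. Then
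\begin{equation}\label{eq:dec}
(a,b)=\bb\,(A,B)+\e\,(A^\sharp,B^\sharp).
\end{equation}
We also put $Z(X,Y)=\int_0^Yv(X,Y')\di Y'$.

\begin{lemma}\label{lem:small}
Let $H$ be large and $\e\le\mu\le H^{-4}$. Suppose that the rescaled front satisfies $|\bb|\le H$, $Y\le H$ and $|v|\le\mu$ on a rectangle with lower left corner at the origin. Then on this rectangle $|A^\sharp|+|B^\sharp|\le C$, and
\begin{gather*}
\alpha=1+O(\mu^2),\qquad b=\bb+O(\mu^2),\qquad B=1+O(\mu^2),\qquad A=Z+O(\mu^2H),\\
a=\e+\bb Z+O(\mu^2H^2),\qquad\beta=\int_0^Xv\di\mm+O(\mu^2H^2),\qquad v=v_0+\int_0^XZ\di\mm+O(\mu^2H^3).
\end{gather*}
\end{lemma}

\begin{proof}
As long as $|\alpha|\le2$ and $|b|\le2H$, the equations give $|a|+|\beta|\le C\mu H^2$. They then give $|b-\bb|+|\alpha-1|\le C\mu^4H^7\le C\mu^2$. By continuity these bounds hold on the whole rectangle. Now $\int|\omega|(\alpha^2+\beta^2)\di Y\le C\mu H$, so the solutions of \eqref{eq:AB} are bounded. This yields $|A|\le C\mu H$ and $|B-1|\le C\mu^4H^6$. The remaining formulas follow by integrating
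\[
A_Y=v+O(\mu^2),\qquad a_Y=v\bb+O(\mu^2H),\qquad\beta_X=v\bb^2+O(\mu^2H^2),
\]
and finally $v_X=ab$.
\end{proof}

The function $b_0$ may change sign infinitely often near $0$. The next lemma shows that, for a regular front, one of the two signs is negligible. The function $I(s)=\sum_{n\ge0}s^n/(n!)^2$ is discussed in Lemma \ref{lem:volt}.

\begin{lemma}\label{lem:sign}
After applying \eqref{eq:sym} with $\mu=-1$ if necessary, we have $b_0(X)>-\rho(X)^{6/5}$ for all small $X>0$. Consequently $v_0(X)=\rho(X)^{1+o(1)}$ as $X\to0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We claim that there are no small labels $X_1<X_2$ such that, with $\e=\rho(X_2)$ and $\eta=\e^{1/5}$, the rescaled front satisfies
\begin{equation}\label{eq:config}
\bb(X_1)=1,\qquad\bb(X_2)=-\eta,\qquad\bb\ge-\eta\ \text{ on }[X_1,X_2].
\end{equation}
Suppose that there are such labels. Note that $|\bb|\le1$ on $[0,X_2]$. Let $H=\e^{-0.1}$ and $\mu=\e^{0.75}$. At $Y=0$ we have $|v|\le\e$. As long as $Y\le H$ and $|v|\le\mu$ on $[0,X_2]$, Lemma \ref{lem:small} gives
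\begin{equation}\label{eq:sign1}
0<a=\e+\bb Z+O(\e^{1.3}),\qquad b=\bb+O(\e^{1.5}),\qquad|Z|\le\e^{0.65}.
\end{equation}
In particular $\bb Z\ge-2\e$. So $Z\le2\e^{0.8}$ where $\bb\le-\eta$, and $Z\ge-2\e^{0.8}$ where $\bb\ge\eta$.

At a label with $\bb\ge-\eta$ there are two possibilities. Either $b\ge0$, or else $|\bb|\le\eta$, $|b|\le2\eta$ and $a\le2\e^{0.85}$. In both cases $v_X=ab\ge-4\e^{1.05}$. Hence $Z_X\ge-4\e^{0.95}$ where $\bb\ge-\eta$. In the same way, $Z_X\le4\e^{0.95}$ where $\bb\le\eta$.

Given $X\le X_2$, compare $Z$ at $X$ with its value at the first label $\ge X$ where $\bb\le-\eta$. This gives $Z\le3\e^{0.8}$. For the lower bound, compare with the first label $\ge X$ where $\bb\ge\eta$ if $X\le X_1$, and with $X_1$ if $X>X_1$. We conclude that
\begin{equation}\label{eq:sign2}
|Z|\le3\e^{0.8},\qquad|v|\le\int_0^{X_2}a|b|\di X\le C\e^{0.8}<\mu/2 .
\end{equation}
By continuity, \eqref{eq:sign1} and \eqref{eq:sign2} hold on all of $[0,X_2]\times[0,H]$.

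Let $X''$ be the first label after $X_1$ with $\bb=1/4$, and let $X'$ be the last label before $X''$ with $\bb=1/2$. By Lemma \ref{lem:flat}, $X''-X'\ge\e^{0.05}/4$. Put
\[
W(X,Y)=\frac\e2+Z(X,Y)-Z(X_1,Y).
\]
On $[X_1,X'']$ we have $v_X>0$, so $W\ge\e/2$. By \eqref{eq:sign1} at $X_1$, we have $Z(X_1,Y)\ge-\e-C\e^{1.3}$. On $[X',X'']$ it follows that $a/\bb\ge2\e+Z-C\e^{1.3}\ge W$, and therefore $W_{XY}=ab\ge W/20$. Thus
\[
W(X,Y)\ge\frac\e2+\frac1{20}\int_{X'}^X\int_0^YW\qquad\text{for }X'\le X\le X'' .
\]
Lemma \ref{lem:volt} gives $W(X'',H)\ge\frac\e2I(\e^{-0.05}/80)$, which tends to infinity as $\e\to0$. This contradicts \eqref{eq:sign2} and proves the claim. By symmetry, the claim also holds for $-\bb$.

\textbf{Step 2.} Call $X>0$ a record if $|b_0(X)|=\rho(X)$. Records accumulate at $0$. Consider a small record at which $b_0>0$. Suppose that there is a later small label with $b_0=-\rho^{6/5}$, and let $X_2$ be the first one. Then $\rho(X_2)=b_0(X_1)$ for some label $X_1$ between the record and $X_2$. This is the configuration \eqref{eq:config}, which is impossible. Hence $b_0>-\rho^{6/5}$ at all later small labels. The symmetric statement holds for negative records. So all small records have the same sign, and the first assertion follows.

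Finally, the negative part of $b_0$ contributes at most $\rho(X)^{6/5}$ to $v_0(X)$. By Lemma \ref{lem:flat}, the positive part contributes $\rho(X)^{1+o(1)}$.
\end{proof}

We now fix the setting for the rest of the section. Let $\e$ be small and put $L=\ln(1/\e)$. Choose $X_1$ with $\mm(X_1)=L$, and consider the rescaled front on the rectangle $\mathcal R=[0,X_1]\times[0,L]$. By Lemmas \ref{lem:sign} and \ref{lem:flat}, there is a number $H=\e^{-o(1)}$ with $H\ge L$ such that, on $[0,X_1]$,
\begin{equation}\label{eq:data}
-\e^{1/6}\le\bb\le H,\qquad0\le v_0\le\e H,\qquad v_0\ge\e/H\ \text{ where }\mm\ge1 .
\end{equation}
For a parameter $\theta\in(0,1/10)$, define
\[
\zeta=\frac{2\sqrt{\mm Y}}L-(1-\theta),\qquad\Gamma=\mathcal R\cap\{\zeta=0\},\qquad\lambda=\sqrt{Y/\mm}.
\]
On $\mathcal R\cap\{\zeta\ge0\}$ we have $L/5\le\mm,Y\le L$, so $5^{-1/2}\le\lambda\le5^{1/2}$. Below, $o(1)$ refers to the limit $\e\to0$ with the other parameters fixed.

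\begin{lemma}\label{lem:lin}
On $\mathcal R\cap\{\zeta\le0\}$ we have $|v|\le\e^{\theta/2}$, and $A,B,A^\sharp,B^\sharp$ are bounded. Uniformly on $\Gamma$,
\[
v=\e^{\theta+o(1)},\qquad A=(1+o(1))\lambda v,\qquad\beta=(1+o(1))\frac v\lambda,\qquad B=1+o(1),\qquad\alpha=1+o(1).
\]
\end{lemma}

\begin{proof}
Let $\phi$ solve $\phi=v_0+\int_0^X\int_0^Y\phi\di Y'\di\mm'$, and put $\Phi=\e He^{2\sqrt{\mm Y}}$. By Lemma \ref{lem:volt} we have $0\le\phi\le\Phi$. Moreover $\Phi\le H\e^\theta$ where $\zeta\le0$.

Suppose that $|v|\le2\Phi$ on a rectangle $[0,X]\times[0,Y]$ contained in $\{\zeta\le0\}$. Apply Lemma \ref{lem:small} on each subrectangle, with $\mu$ equal to $2\Phi$ at its upper right corner. It shows that $v$ satisfies the same equation as $\phi$, up to an error $O(H^3\Phi^2)$. By the Cauchy--Schwarz inequality,
\[
e^{2\sqrt{(\mm-\mm')(Y-Y')}}\,\Phi(X',Y')\le\Phi(X,Y).
\]
So Lemma \ref{lem:volt} gives $|v-\phi|\le CH^5\Phi^2$, which is $o(\Phi)$. By continuity, this estimate holds wherever $\zeta\le0$. Using Lemma \ref{lem:small} again, we see that $v$, $\beta$ and $A$ differ by $O(H^6\Phi^2)\le\e^{2\theta-o(1)}$ from, respectively,
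\begin{align*}
\phi&=v_0+\int_0^XYI'\big(Y(\mm-\mm')\big)v_0(X')\di\mm',\\
\int_0^X\phi\di\mm'&=\int_0^XI\big(Y(\mm-\mm')\big)v_0(X')\di\mm',\\
\int_0^Y\phi\di Y'&=Yv_0+\int_0^XY^2I''\big(Y(\mm-\mm')\big)v_0(X')\di\mm' .
\end{align*}
These formulas follow from Lemma \ref{lem:volt}, and all the integrands are nonnegative.

Consider a point of $\Gamma$ and fix a small $\eta>0$. By \eqref{eq:data}, each of the three integrals is at most $\e^{\theta-o(1)}$, and the part $1\le\mm'\le2$ contributes at least $\e^{\theta+o(1)}$. The part $\mm'\ge\eta\mm$ contributes at most $\e H^4e^{(1-\theta)L\sqrt{1-\eta}}\le\e^{\theta+\eta/4}$. This is negligible, and so are the terms $v_0$ and $Yv_0$. For $\mm'\le\eta\mm$, the second and the third kernel are equal to the first one multiplied by $(1+O(\eta)+o(1))\lambda^{-1}$ and $(1+O(\eta)+o(1))\lambda$, respectively. Since $\eta$ is arbitrary, the lemma follows.
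\end{proof}

\subsection{Fronts at a maximum: the kink}
Let $v_1$ be the first positive maximum point of $\gamma$, so that $\gamma(v_1)=0$. Let $v_*\in(0,v_1)$ be the minimum point. On $[0,v_1]$ we define
\[
h(v)=\sqrt{-\tanh(\gamma/2)},\qquad G(v)=\int_0^v\cosh(\gamma/2)\,h\di v',\qquad G_1=G(v_1).
\]
The function $h$ is positive on $(0,v_1)$ and vanishes to first order at both endpoints. Moreover,
\begin{equation}\label{eq:h}
h(v)=v+O(v^2),\qquad|\omega|\le Ch,\qquad hh'=\omega(1-h^4).
\end{equation}
A wave that travels with speed $-1$ satisfies $hR=S/h=\text{constant}$. We will show that the front is close to such a wave, with the slowly varying constant $1/\lambda$.

Let $v^*(X,Y)$ be the maximum of $v$ on $[0,X]\times[0,Y]$. For a small $\delta>0$, put
\[
\Omega_1=\mathcal R\cap\{\zeta\ge0,\ v^*\le v_1-\delta\}.
\]
We choose first $\delta$, then $\theta\le\delta$, and then $\e$ small. The constants $C$, and those implied by $O$ and $\asymp$, depend only on $\gamma$.

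\begin{lemma}\label{lem:kink}
On $\Omega_1$ the following estimates hold:
\begin{gather*}
v_Y>0,\qquad v_X\ge-\e^{1/2},\qquad\zeta\le C\theta,\qquad|\lambda Q-G(v)|\le\delta,\\
\alpha\asymp1,\qquad B\asymp1,\qquad A\asymp h(v),\qquad\beta\asymp h(v),\qquad|A^\sharp|+|B^\sharp|\le C .
\end{gather*}
\end{lemma}

\begin{proof}
Put
\[
p=\frac BA,\qquad q=\frac\beta\alpha,\qquad K=hp,\qquad J=\frac qh,\qquad k=\ln(\lambda K),\qquad j=\ln(\lambda J).
\]
By Lemma \ref{lem:lin}, $k$ and $j$ are $o(1)$ on $\Gamma$. From any point of $\Omega_1$, the segments going down and going to the left stay in $\Omega_1$ until they reach $\Gamma$.

\textbf{Step 1.} Suppose that $k$ and $j$ are defined and satisfy $|k|,|j|\le1$ on the part of $\Omega_1$ that lies below and to the left of some point. We derive the basic estimates on this part. We have $q\asymp h$ and $p\asymp1/h$. Thus $v_Y=\alpha^2q>0$ and $v\ge\e^{2\theta}$. Along vertical segments, \eqref{eq:AB} reads
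\[
\frac{\mathrm dA}{\mathrm dv}=\frac\omega qB,\qquad\frac{\mathrm dB}{\mathrm dv}=\omega qA .
\]
The coefficients are bounded by \eqref{eq:h}. So $A,B,A^\sharp,B^\sharp$ are bounded. Since $\mathrm d\ln B/\mathrm dv=\omega q/p$ is bounded, we get $B\asymp1$ and $A\asymp h$.

Put $\nu=\bb^2AB\ge0$. By \eqref{eq:dec},
\begin{equation}\label{eq:nu}
v_X=ab=\nu+O(\e H),\qquad a^2=\nu/p+O(\e H),\qquad b^2=\nu p+O(\e H).
\end{equation}
Hence $|(\ln\alpha)_X|=|\omega q|a^2\le Cv_X+C\e H$. Integrating from $\Gamma$, we obtain $\alpha\asymp1$ and $\beta\asymp h$. Therefore $v_Y\ge C^{-1}\min(v,\delta)$. So the vertical distance to $\Gamma$ is at most $C\theta L+C/\delta$, and it follows that $\zeta\le C\theta$.

\textbf{Step 2.} We have $p_Y=\omega\alpha^2(q^2-p^2)$ and $q_X=\omega(b^2-q^2a^2)$. Using \eqref{eq:h} and \eqref{eq:nu}, we compute
\[
K_Y=\frac\omega{h^2J}(J-K)(K+h^4J)\,v_Y,\qquad J_X=\frac\omega{h^2K}(K-J)(K+h^4J)\,\nu+O(\e H/h).
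\]
Consequently,
\begin{equation}\label{eq:kj}
k_Y=F\,(j-k)\,v_Y+\frac1{2Y},\qquad j_X=F\,(k-j)\,\nu-\frac{\bb^2}{2\mm}+O(\e^{1/2}),
\end{equation}
where
\[
F=\frac\omega{h^2}\cdot\frac{K+h^4J}{KJ}\cdot\frac{J-K}{j-k}.
\]
We have $F\ge0$ for $v\le v_*$, and $|F|\le C/\delta$ for $v_*\le v\le v_1-\delta$. So $F\ge-N/2$ with $N=C/\delta$. We introduce the barrier
\[
\Psi=e^{Nv}(\theta+\theta X+2\zeta).
\]
By Step 1, $\theta\le\Psi\le Ce^{Nv_1}\theta<1$ if $\theta$ is small.

We claim that $|k|,|j|<\Psi$ on $\Omega_1$. Otherwise, take a point with minimal $X+Y$ at which the inequality $\max(|k|,|j|)<\min(\Psi,1)$ fails. This point is not on $\Gamma$. Step 1 applies below and to the left of it, and by continuity at the point itself. Hence $\max(|k|,|j|)=\Psi$ there. Note that
\[
2\zeta_Y\ge\frac{0.9}Y,\qquad2\zeta_X\ge\frac{0.9\,\bb^2}\mm .
\]
If $\pm k=\Psi$, then \eqref{eq:kj} gives
\[
\pm k_Y\le N\Psi v_Y+\frac1{2Y}<\Psi_Y .
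\]
If $\pm j=\Psi$, then \eqref{eq:kj} and \eqref{eq:nu} give, for small $\e$,
\[
\pm j_X\le N\Psi\nu+\frac{\bb^2}{2\mm}+C\e^{1/2}<N\Psi v_X+\theta+2\zeta_X\le\Psi_X .
\]
Both cases contradict minimality. This proves the claim, and so the estimates of Step 1 hold on all of $\Omega_1$.

\textbf{Step 3.} By \eqref{eq:QD}, $Q_Y=\cosh(\gamma/2)\,hJ\,v_Y$. On $\Gamma$ we have $Q=o(1)$, by Lemma \ref{lem:lin} and \eqref{eq:energy}. Along a vertical segment in $\Omega_1$, the function $\lambda$ changes by a factor $1+O(\theta)$, and $\lambda J=1+O(e^{Nv_1}\theta)$. Integrating, we obtain $|\lambda Q-G(v)|\le\delta$ if $\theta$ and $\e$ are small.
\end{proof}

By Lemma \ref{lem:kink}, the value of $Q$ carried by the kink is about $G_1/\lambda$, and it decreases as the kink moves toward $X=0$. On the other hand, $Q_Y\ge0$ everywhere, and $Q_X=0$ where $v=v_1$. These two facts lead to the desired contradiction.

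\begin{proposition}\label{prop:max}
If $0$ is a maximum point of $\gamma$, the front is not regular.
\end{proposition}

\begin{proof}
We keep the assumption that the front is regular, and the setting above.

\textbf{Step 1. The back of the kink.} Let $\Sigma=\mathcal R\cap\{v^*=v_1-\delta\}$. By Lemma \ref{lem:lin}, $\Sigma\subset\Omega_1$. The bounds for $v_X$ and $v_Y$ in Lemma \ref{lem:kink} give $v\ge v_1-\delta-\e^{1/2}$ on $\Sigma$. Hence
\begin{equation}\label{eq:Sigma}
\alpha\asymp1,\qquad B\asymp1,\qquad A\asymp\delta,\qquad\beta\asymp\delta,\qquad Q=\frac{G_1+O(\delta)}\lambda\qquad\text{on }\Sigma .
\end{equation}
Since $0\le\zeta\le C\theta$ on $\Sigma$, we also have $1/\lambda=(1+O(\theta))\,2\mm/L=(1+O(\theta))\,L/(2Y)$ there. The point $(X_1,L/2)$ has $\zeta\ge\sqrt2-1$, so it is not in $\Omega_1$. Thus $\Sigma$ contains a point $P_0=(X_1,Y_0)$ with $Y_0<L/2$. For small $\delta$, we conclude that
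\begin{equation}\label{eq:Qvalues}
Q(P_0)\ge\tfrac32G_1,\qquad Q\le G_1\ \text{ on }\Sigma\cap\{Y\ge\tfrac34L\},\qquad Q<3G_1\ \text{ on }\mathcal R\cap\{v^*\le v_1-\delta\}.
\end{equation}

\textbf{Step 2. Almost monotonicity behind the kink.} Define
\[
\Omega_2=\mathcal R\cap\{v_1-\delta\le v^*\le v_1,\ Q\le3G_1\}.
\]
From any point of $\Omega_2$, the segments going down and going to the left stay in $\Omega_2$ until they reach $\Sigma$. We claim that, on $\Omega_2$,
\begin{equation}\label{eq:O2}
v>v_1-2\delta,\qquad v_X\ge-\e^{1/4},\qquad a^2\le Cv_X+C\e^{1/4},\qquad|b|\le CH .
\end{equation}
Suppose that $v\ge v_1-2\delta$ on the part of $\Omega_2$ below and to the left of some point. On this part $-C\delta\le\omega\le0$. Consider a vertical segment in it which starts on $\Sigma$. Along the segment we have $\int\beta^2\di Y\le3G_1$ by \eqref{eq:QD}, and $\int\alpha^2\di Y\le CL$ by \eqref{eq:energy}. We distinguish two cases.

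First let $\bb\ge\e^{1/6}$. At the starting point, \eqref{eq:dec} and \eqref{eq:Sigma} give $b\asymp\bb$ and $a\le C\delta\bb$. As long as $b>0$, the function $a$ is nonincreasing, and it is positive because the front is regular. So $b$ is nonincreasing too, and it loses at most $\int|\omega|\beta^2a\di Y\le C\delta^2\bb$. Hence $b\asymp\bb$ and $0<a\le C\delta b$ along the whole segment.

Otherwise $|\bb|\le\e^{1/6}$, by \eqref{eq:data}. Then Gronwall's inequality gives
\[
|a|+|b|\le C\e^{1/6}e^{C\delta L}=C\e^{1/6-C\delta}\le\e^{1/8}.
\]

In both cases the last three estimates in \eqref{eq:O2} hold. Integrating the bound for $v_X$ from $\Sigma$, we obtain $v\ge v_1-\delta-2\e^{1/4}$. So there is no point of $\Omega_2$ with $v\le v_1-2\delta$ and minimal $X+Y$. This proves \eqref{eq:O2}.

\textbf{Step 3. Large values of $Q$ force $v$ to decrease.} Let $(X,Y)\in\Omega_2$, and let $(X',Y)\in\Sigma$ with $X'\le X$. On the segment between these points we have $\beta_X=\omega b^2\alpha\le0$, so $\beta\le C\delta$. Hence $\alpha_X=\omega a^2\beta\ge-C\delta^2a^2$. Since $\int a^2\di X\le C$ by \eqref{eq:O2}, it follows that $\alpha\ge C^{-1}$ on $\Omega_2$. Furthermore, $|\sinh(\gamma/2)|\le C\delta|\omega|$ on $\Omega_2$. Therefore
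\[
Q(X,Y)-Q(X',Y)\le C\delta\int_{X'}^X|\omega|b^2\alpha=C\delta\big(\beta(X',Y)-\beta(X,Y)\big).
\]
In view of \eqref{eq:Sigma} and \eqref{eq:Qvalues}, for small $\delta$ we obtain
\begin{equation}\label{eq:down}
v_Y=\alpha\beta\le-C^{-1}\qquad\text{on }\Omega_2\cap\{Y\ge\tfrac34L,\ Q\ge\tfrac54G_1\}.
\end{equation}

\textbf{Step 4. The contradiction.} For $X\le X_1$, let $\bar Y(X)$ be the first $Y\le L$ at which $v^*=v_1$ or $Q=3G_1$. Put $\bar Y(X)=L$ if there is no such $Y$. The function $\bar Y$ is nonincreasing, and it equals $L$ for small $X$.

Let $\Upsilon$ be the following curve. It starts at $P_0$ and goes up to $(X_1,\bar Y(X_1))$. Then it follows the graph of $\bar Y$ to the left, with the jumps filled by vertical segments. It stops when it first reaches $Y=L$. This is a Lipschitz curve along which $X$ is nonincreasing and $Y$ is nondecreasing. By \eqref{eq:Qvalues} and continuity, it is contained in $\Omega_2$.

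Suppose that $\bar Y(X)<L$ and $Q(X,\bar Y(X))<3G_1$. Then $v(X',\bar Y(X))=v_1$ for some $X'\le X$. By \eqref{eq:O2}, at the point $(X,\bar Y(X))$ we have $v\ge v_1-\e^{1/4}$, and therefore
\[
0\le Q_X=|\sinh(\gamma/2)|\,b^2\le C\e^{1/2}H^2 .
\]
Since $Q_Y\ge0$, the function $Q$ decreases by at most $C\e^{1/2}H^2=o(1)$ along any arc of $\Upsilon$ on which $Q<3G_1$. With \eqref{eq:Qvalues}, this shows that $Q\ge\frac54G_1$ on all of $\Upsilon$.

Now \eqref{eq:down} applies on the part of $\Upsilon$ where $\frac34L\le Y\le L$. Along this part, by \eqref{eq:O2},
\[
\mathrm dv=v_X\di X+v_Y\di Y\le\e^{1/4}|\mathrm dX|-C^{-1}\di Y .
\]
So $v$ decreases by at least $L/(4C)-\e^{1/4}$, which tends to infinity as $\e\to0$. This is impossible, because $v_1-2\delta<v\le v_1$ on $\Omega_2$.
\end{proof}

By assumption (C), Propositions \ref{prop:noncrit}, \ref{prop:min} and \ref{prop:max} cover all cases. This completes the proof of Proposition \ref{prop:key}, and hence of Theorem \ref{thm:main}.

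\appendix

\section{Two elementary facts}\label{app}

The two lemmas below are classical. We include the short proofs.

\begin{lemma}\label{lem:flat}
Let $b_0$, $\rho$ and $m$ be as in Definition \ref{def:front}, and let $\eta>0$. For all small $X>0$, we have $|b_0'|\le\rho(X)^{1-\eta}$ on $(-\infty,X]$. Consequently, if $X'\le X$ and $|b_0(X')|=\rho(X)$, then $|b_0|\ge\rho(X)/2$ on an interval of length $\rho(X)^\eta/2$ that ends at $X'$. In particular, $m(X)=\rho(X)^{2+o(1)}$ as $X\to0$.
\end{lemma}

\begin{proof}
Let $y\le X$, $\ell>0$ and $n\geq2$. We use Taylor's formula on $[y-\ell,y]$ and the equivalence of norms on polynomials of degree less than $n$. They give
\[
|b_0'(y)|\le C_n\big(\ell^{-1}\rho(X)+\ell^{n-1}\|b_0^{(n)}\|_{L^\infty}\big).
\]
Choose $n>1/\eta$ and $\ell=\rho(X)^{1/n}$. Since $\rho(X)\to0$, the first assertion follows. The others are immediate, because $m(X)\le\rho(X)^2$.
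\end{proof}

\begin{lemma}\label{lem:volt}
Let $I(s)=\sum_{n\ge0}s^n/(n!)^2$ for $s\ge0$.
\begin{enumerate}
\item[(i)] We have $(sI')'=I$, $(s^2I'')'=sI'$ and $0\le I^{(n)}\le I\le e^{2\sqrt s}$. As $s\to\infty$, we have $I^{(n)}(s)\sim s^{-n/2}I(s)$ and $\ln I(s)=2\sqrt s+O(\ln s)$.
\item[(ii)] Let $\mm$ be a nondecreasing $C^1$ function with $\mm(0)=0$, and let $E$ be continuous. The unique continuous solution of $\phi=E+\int_0^X\int_0^Y\phi\di Y'\di\mm'$ is
\[
\phi=E+\int_0^X\int_0^YI\big((\mm-\mm')(Y-Y')\big)E(X',Y')\di Y'\di\mm' ,
\]
where $\mm=\mm(X)$ and $\mm'=\mm(X')$. In particular, $\phi$ depends monotonically on $E$, and $\phi=I(\mm Y)$ if $E\equiv1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities and inequalities in (i) can be read off from the series. The asymptotic formulas follow from $I^{(n)}(s)=s^{-n/2}I_n(2\sqrt s)$, where the modified Bessel functions satisfy $I_n(z)\sim e^z/\sqrt{2\pi z}$. For (ii), the $(n+1)$-th power of the integral operator has the kernel $(\mm-\mm')^n(Y-Y')^n/(n!)^2$, and we sum the Neumann series.
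\end{proof}

\end{document}
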